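# On uniformising modular curves by radicals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a modular curve of large level is not dominated by any Galois cover of the line whose group has a given exponent. This solves the bounded exponent case of Zariski's problem on uniformisation by radicals, with explicit curves over $\mathbb Q$. We deduce that no Galois extension of finite exponent of a function field of characteristic zero is large.

**2020 Mathematics Subject Classification:** 14H30, 11G18, 12E30, 30F45.

## 1. Introduction

We begin with a classical problem. Unless stated otherwise, curves are complex, smooth, projective and connected. A *cover of the line* is a non-constant morphism $\pi:X\to\mathbb P^1$ from a curve $X$. It *dominates* a curve $C$ if there is a non-constant morphism $X\to C$.

A curve of genus at most 6 has a map of degree at most 4 to the line, so its points can be expressed by radicals in a parameter $t$. Zariski [17] proved that the generic curve of genus at least 7 has no map to the line with solvable monodromy group. This does not exclude a parameterisation by radicals, since $t$ need not be a function on the curve. Zariski's Conjecture (ZC) asserts that the generic curve of genus at least 7 is not even dominated by a solvable cover of the line. Pirola and Schlesinger [15] showed that the two properties differ for special curves. ZC is open.

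Variation of moduli gives some information. If $C$ is dominated by a cover with group $(\mathbb Z/2)^n$, then its Jacobian receives a non-constant map from a double cover of the line. By a theorem of Pirola [14], this is impossible for the generic curve of genus 3. Such arguments discard countably many subvarieties of moduli space, and so do not apply to any curve over $\overline{\mathbb Q}$.

For a given curve, the usual obstruction is gonality. By Zograf [19] and Abramovich [2], a cover of the line which dominates the modular curve $X_0(N)$ has degree $\gg N$. So a parameterisation of $X_0(N)$ by square roots must use many of them. But gonality does not prevent them from all being square roots of polynomials in $t$. We know of no published example of a curve over $\overline{\mathbb Q}$ for which even this has been excluded.

We show that the degree may be replaced by the exponent of the Galois group.

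**1.1. Theorem.** *For every $e\ge1$ there exists $N(e)$ such that, if $N\ge N(e)$, then $X_0(N)$ is not dominated by any Galois cover of the line whose group has exponent dividing $e$.*

Neither the degree nor the number of branch points is restricted, and the group need not be solvable.

**1.2. Corollary.** *Fix $n$ and $k$. For large $N$, the curve $X_0(N)$ has no non-constant parameterisation by radicals of order at most $n$ nested to depth at most $k$, however many radicals are used. The same holds if roots of arbitrary equations of degree at most $n$ are allowed in place of radicals.*

For a cover of the line $\pi$, consider the subgroups of its monodromy group that can be generated by four elements. Let $m(\pi)$ be the largest size of an orbit of such a subgroup on an unramified fibre. Then $m(\pi)\le\deg\pi$, but $m(\pi)$ can be far smaller. For a cover with group $(\mathbb Z/2)^n$ it is at most 16.

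**1.3. Theorem.** *There is an absolute constant $c>0$ such that every cover of the line which dominates $X_0(N)$ satisfies $m(\pi)\ge c\log N$.*

These results follow from an inequality valid for all hyperbolic Riemann surfaces $Y$ of finite area. Let $\overline Y$ be the curve obtained by filling in the cusps, if there are any. Let $Y_{>R}$ be the set of points at which the injectivity radius exceeds $R$.

**1.4. Theorem.** *If $\pi$ dominates $\overline Y$ then, for every $R>0$,*
$$
{\rm area}(Y_{>R})\le\frac{10^4\,m(\pi)}{R}\,{\rm area}(Y).
$$

Hwang and To [11] bound the gonality from below in terms of the injectivity radius. The point of 1.4 is that the degree of $\pi$ does not appear.

We apply this to infinite extensions of function fields. Following Pop [16], a field $L$ is *large* (or *ample*) if every smooth curve over $L$, not necessarily projective, which has an $L$-point has infinitely many. It is usually difficult to show that an infinite algebraic extension is not large; see [3, 12].

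**1.5. Theorem.** *Let $K$ be a finitely generated transcendental extension of a field $k$ of characteristic zero. Let $L/K$ be a Galois extension, possibly infinite, whose group has exponent dividing $e$.*

*(a) There exists $B=B(K,e)$ with the following property. If $E/L$ is an elliptic curve with $j(E)$ transcendental over $k$, then every cyclic subgroup of $E$ defined over $L$ has order at most $B$. In particular $\#E(L)_{\rm tors}\le B^2$.*

*(b) The field $L$ is not large.*

For example, $L$ may be the compositum of all extensions of $\mathbb Q(t)$ of degree at most $n$. In (a), the curve $E$ need not be defined over an extension of $K$ of bounded degree.

To prove 1.4 we subdivide the $t$-plane into dyadic squares. The area of the map to $Y$ becomes a telescoping sum, with one term for each connected lift of a $2\times2$ grid. Each lift has at most $m(\pi)$ sheets, and its term vanishes unless its image in $Y$ is long. The long images, at all scales together, are controlled by the Hardy–Littlewood maximal theorem. This is modelled on the estimate of Bourgain, Brezis and Nguyen [5] for the degree of a map between spheres, and on Nguyen's use of the maximal theorem along lines in [13].

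We prove 1.4 in §2, and 1.1–1.3 in §3. We do not prove ZC itself. In §4 we obtain its bounded exponent case in all large genera, and explain why our criterion cannot give the whole conjecture. In §5 we treat targets of higher dimension, and in §6 we prove 1.5.

## 2. Proof of Theorem 1.4

Let $f:X\to\overline Y$ have degree $d\ge1$, and put $m=m(\pi)$. Let $S\subset\mathbb P^1$ be the finite set consisting of the branch points of $\pi$ and the points of $\pi(f^{-1}(\overline Y\setminus Y))$. After a Möbius transformation we may assume that $\infty\notin S$.

Give $X'=\pi^{-1}(\mathbb C\setminus S)$ the Euclidean metric and Lebesgue measure $\mu$ pulled back from $\mathbb C$. Let $\rho$ be the norm of $df$ with respect to this metric and the hyperbolic metric on $Y$. As $f$ is holomorphic,
$$
A:=\int_{X'}\rho^2\,d\mu=d\cdot{\rm area}(Y).
$$
Since $\infty\notin S$, we have $\rho(x)=O(|\pi(x)|^{-2})$ as $\pi(x)\to\infty$. For a path $\gamma$ in $X'$, let $|\gamma|$ be the hyperbolic length of $f\circ\gamma$. For a finite graph $\Sigma\subset X'$, let $|\Sigma|$ be the sum of $|\gamma|$ over its edges.

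Let $D>0$ and $u\in[-D/2,D/2]^2\subset\mathbb C$, and put $Q_0=u+[-D,D]^2$. By repeated quartering, divide $Q_0$ into $4^n$ closed *squares of level $n$*, with side $\delta_n=2^{1-n}D$. Call $u$ *admissible* if, for every $n$, no horizontal or vertical line through a point of $u+\delta_n\mathbb Z[i]$ meets $S$. Almost every $u$ is admissible.

For admissible $u$, an *edge of level $n$* is a lift to $X'$ of a side of a square of level $n$. For $\lambda>0$, let $W(u)$ be the sum of $|\gamma|$ over all edges $\gamma$, of all levels $n\ge1$, with $|\gamma|\ge\lambda$.

**2.1. Lemma.** *For all $D,\lambda>0$ there is an admissible $u$ with $W(u)\le16A/\lambda$.*

**Proof.** A horizontal line which misses $S$ lifts to $\deg\pi$ copies of $\mathbb R$. For $x$ on such a lift, write $x+s$ for its translate along the lift, and put
$$
\ell_\delta(x)=\int_0^\delta\rho(x+s)\,ds,\qquad \rho^*(x)=\sup_{\delta>0}\frac{\ell_\delta(x)}{\delta}.
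$$
The one-sided maximal operator on $L^2(\mathbb R)$ has norm at most 2, by Hardy and Littlewood [10]. We apply this on each lifted line. Fubini's theorem then gives $\int(\rho^*)^2d\mu\le4A$.

Let $n\ge1$, so that $D/\delta_n$ is an integer. For any measurable $h\ge0$ on $\mathbb C$, the mean over $u$ of $\sum_{z\in u+\delta_n\mathbb Z[i]}h(z)$ is $\delta_n^{-2}\int_{\mathbb C}h$. The left endpoints of the horizontal edges of level $n$ lie over $u+\delta_n\mathbb Z[i]$. So their mean contribution to $W(u)$ is at most
$$
\delta_n^{-2}\int_{\{\ell_{\delta_n}\ge\lambda\}}\ell_{\delta_n}\,d\mu
\ \le\ \int_{\{\delta_n\rho^*\ge\lambda\}}\frac{\rho^*}{\delta_n}\,d\mu .
$$
For fixed $x$, the sum of $1/\delta_n$ over those $n$ with $\delta_n\rho^*(x)\ge\lambda$ is at most $2\rho^*(x)/\lambda$. Hence the horizontal edges of all levels contribute on average at most
$$
\frac2\lambda\int(\rho^*)^2d\mu\le\frac{8A}\lambda .
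$$
The same holds for the vertical edges. ∎

Fix a smooth function $\phi:Y\to[0,1]$ with compact support in the open set $Y_{>R}$. Let $\omega$ be $\phi$ times the area form. We keep the same names for their lifts to the universal cover $\mathbb H$. For $p\in\mathbb H$, with polar coordinates $(r,\vartheta)$ centred at $p$, put
$$
\theta_p=\Big(\int_0^r\phi(s,\vartheta)\sinh s\,ds\Big)\,d\vartheta .
$$
This is the smooth primitive of $\omega$ given by the Poincaré lemma in normal coordinates. Its norm is at most $(\cosh r-1)/\sinh r<1$. It vanishes on any convex set containing $p$ on which $\phi$ vanishes.

Fix an admissible $u$. A *circuit* of a square $Q$ is a component of $\pi^{-1}(\partial Q)$, oriented by the boundary orientation of $Q$. On each circuit $c$ choose a starting point, once and for all. Lift $f\circ c$ to a path $\tilde c$ in $\mathbb H$, let $p$ be its initial point, and put
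$$
a(c)=\int_{\tilde c}\theta_p .
$$
This does not depend on the lift. It has the following properties.

(i) $|a(c)|\le|c|$.

(ii) If $f\circ c$ is null-homotopic in $Y$, then $a(c)$ is the integral of any primitive of $\omega$ over any lift. Indeed the lifts are then closed, and two primitives on $\mathbb H$ differ by an exact form.

(iii) If $\tilde c$ lies in a convex set on which $\phi$ vanishes, then $a(c)=0$.

For a square $Q$, let $G_Q$ be the union of the boundaries of its four quarters. This graph has 9 vertices and 12 edges, so its fundamental group is free of rank 4. A component $\Sigma$ of $\pi^{-1}(G_Q)$ therefore covers $G_Q$ with degree at most $m$, and has at most $12m$ edges.

Call the circuits of $Q$ lying in $\Sigma$ *outer*, and the circuits of the four quarters lying in $\Sigma$ *inner*. Put
$$
b(\Sigma)=\sum_{c\ {\rm inner}}a(c)-\sum_{c\ {\rm outer}}a(c).
$$

**2.2. Lemma.** *We have $|b(\Sigma)|\le2|\Sigma|$. If $|\Sigma|\le R/3$ then $b(\Sigma)=0$.*

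**Proof.** Each edge of $\Sigma$ lies on exactly two of these circuits, so the first claim follows from (i). Now let $|\Sigma|\le R/3$.

Suppose first that $f$ is trivial on $\pi_1(\Sigma)$. Then $f|_\Sigma$ lifts to $\mathbb H$. By (ii) we may compute all the $a(c)$ using this lift and a single primitive. As a 1-chain, $\partial Q$ is the sum of the boundaries of the quarters. So the inner circuits and the outer circuits have the same sum as 1-chains on $\Sigma$, and $b(\Sigma)=0$.

Otherwise some simple cycle in $\Sigma$ has essential image in $Y$, because $\pi_1(\Sigma)$ is generated by conjugates of simple cycles. At a point $y$ of this image the injectivity radius is at most $R/6$. Let $c$ be an inner or outer circuit, and let $p$ be the initial point of $\tilde c$. The image of $p$ in $Y$ is within $R/3$ of $y$, and $\tilde c$ lies in the closed ball of radius $R/3$ about $p$. The injectivity radius is 1-Lipschitz, so it is at most $5R/6$ on the image of this ball. Thus $\phi$ vanishes on the ball, and $a(c)=0$ by (iii). ∎

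**2.3. Proof of Theorem 1.4.** Take $D$ large and $\lambda=R/(72m)$, and choose $u$ by 2.1. Let $A_n$ be the sum of $a(c)$ over all circuits of all squares of level $n$.

At level 0, property (i) and the decay of $\rho$ give $A_0=O(1/D)$, uniformly in $u$.

Next consider large $n$. Choose horoball neighbourhoods of the cusps of $Y$ on which $\phi$ vanishes. A square $Q$ of large level contains at most one point of $S$, and that point is interior. So the components of $\pi^{-1}(Q)$ are closed discs $\Delta$, bounded by the circuits of $Q$. If $f(\Delta)\subset Y$, then $a(\partial\Delta)=\int_\Delta f^*\omega$ by (ii) and Stokes's theorem. If $f(\Delta)$ contains a cusp then, for large $n$, it lies in the chosen neighbourhood of that cusp. Horoballs are convex, so by (iii) both sides of the same equation vanish. Hence, for large $n$,
$$
A_n=\int_{\pi^{-1}(Q_0)}f^*\omega=d\int_Y\omega+O(1/D^2).
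$$

The difference $A_{n+1}-A_n$ is the sum of $b(\Sigma)$ over the components $\Sigma$ of $\pi^{-1}(G_Q)$, as $Q$ runs over the squares of level $n$. By 2.2, only those with $|\Sigma|>R/3$ contribute. In such a $\Sigma$, the edges with $|\gamma|<\lambda$ have total length at most $12m\lambda=R/6<|\Sigma|/2$. Therefore
$$
|b(\Sigma)|\le2|\Sigma|\le4\sum_{\gamma\subset\Sigma,\ |\gamma|\ge\lambda}|\gamma|,
$$
where $\gamma$ runs over edges of level $n+1$. Each such edge lies in at most two of the graphs $\Sigma$. Summing over all levels, we obtain
$$
\sum_{n\ge0}|A_{n+1}-A_n|\le8W(u)\le\frac{128A}{\lambda}=\frac{9216\,m}{R}\,d\cdot{\rm area}(Y).
$$
Letting $D\to\infty$ and dividing by $d$ gives $\int_Y\omega\le9216\,m\,{\rm area}(Y)/R$. Finally, let $\phi$ increase to the characteristic function of $Y_{>R}$. ∎

## 3. Proof of Theorems 1.1 and 1.3

To avoid elliptic points we use $\Gamma_N=\Gamma_0(N)\cap\Gamma(2)$, whose image in ${\rm PSL}_2(\mathbb Z)$ is torsion-free. Put $Y_N=\Gamma_N\backslash\mathbb H$. The next lemma is an instance of Benjamini–Schramm convergence of congruence covers (compare [1]). We give a direct proof.

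**3.1. Lemma.** *Let $R=(\log N)/20$. For large $N$, the set $(Y_N)_{>R}$ has at least half the area of $Y_N$.*

**Proof.** Fix a compact set $F\subset\mathbb H$ which injects into $\Gamma(2)\backslash\mathbb H$ and has at least three quarters of its area. The cosets $\Gamma_Ng$ in $\Gamma(2)$ number at least $N/6$, and the corresponding sets $gF$ have disjoint images in $Y_N$. The map $\Gamma_Ng\mapsto g^{-1}(1:0)$ embeds these cosets in $\mathbb P^1(\mathbb Z/N)$.

Call a coset *bad* if the injectivity radius is at most $R$ somewhere on the image of $gF$. In that case some $\gamma\in\Gamma(2)\setminus\{\pm1\}$ moves a point of $F$ by at most $2R$ and satisfies $g\gamma g^{-1}\in\Gamma_N$. So $\gamma$ fixes $g^{-1}(1:0)$. The entries of $\gamma$ are $O(e^R)$, which leaves $O(e^{4R})$ possibilities.

Write $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}$. Its fixed points $(x:y)$ are zeros modulo $N$ of the non-zero form
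$$
q(x,y)=cx^2+(d-a)xy-by^2 .
$$
Let $h=O(e^R)$ be the greatest common divisor of the coefficients of $q$. Let $p^k$ and $p^v$ be the exact powers of a prime $p$ dividing $N$ and $h$, with $k\ge1$.

Over $\overline{\mathbb Q}_p$, the form $p^{-v}q$ is a product of two primitive linear forms. If $k>v$, then at a zero modulo $p^k$ one of these has absolute value at most $p^{-(k-v)/2}<1$. In each of the charts $(x:1)$ and $(1:y)$, the zeros therefore lie in at most two discs of that radius. This gives at most $4p^{(k+v)/2}$ zeros in $\mathbb P^1(\mathbb Z/p^k)$. The same bound is trivial if $k\le v$.

Thus $\gamma$ has at most $4^{\nu}(hN)^{1/2}=O(e^RN^{2/3})$ fixed points, where $\nu$ is the number of primes dividing $N$. The number of bad cosets is therefore $O(e^{5R}N^{2/3})=O(N^{11/12})$. So their proportion tends to zero. ∎

**3.2. Proof of Theorem 1.3.** Suppose $\pi:X\to\mathbb P^1$ dominates $X_0(N)$. The map $\overline Y_N\to X_0(N)$ has degree at most 6. Normalising a component of the fibre product, we get a curve $X_1$ of degree at most 6 over $X$ which maps onto $\overline Y_N$. The composite $\pi_1:X_1\to\mathbb P^1$ satisfies $m(\pi_1)\le6m(\pi)$. For large $N$, 1.4 and 3.1 give
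$$
\frac12\le\frac{20\cdot10^4\cdot6\,m(\pi)}{\log N}.
$$
The remaining $N$ are covered by decreasing $c$, since $m(\pi)\ge1$. ∎

We use the solution of the restricted Burnside problem: *for all $r,e$ there is a bound $\beta(r,e)$ for the order of a finite group of exponent dividing $e$ which is generated by $r$ elements.* This is Zelmanov's theorem [18] for prime powers $e$. The general case follows by Hall–Higman [9] and the classification of finite simple groups.

**3.3. Proof of Theorem 1.1 and Corollary 1.2.** A Galois cover whose group has exponent dividing $e$ satisfies $m(\pi)\le\beta(4,e)$. So 1.1 follows from 1.3.

For 1.2, put $K_0=\mathbb C(t)$, and let $K_{i+1}$ be the compositum of all extensions of $K_i$ of degree at most $n$. Each $K_i$ is Galois over $K_0$, and ${\rm Gal}(K_{i+1}/K_i)$ has exponent dividing $n!$. Hence ${\rm Gal}(K_k/K_0)$ has exponent dividing $(n!)^k$. A parameterisation as in 1.2 is a non-constant point of $X_0(N)$ over $K_k$. Such a point is defined over a finite Galois subextension of $K_k/K_0$, and 1.1 applies. ∎

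## 4. How much of ZC does this give?

The obstruction in 1.4 persists under small deformations. It therefore applies both to curves over $\overline{\mathbb Q}$ and to the generic curve.

**4.1. Theorem.** *Let $m\ge1$. For every sufficiently large $g$ there is a non-empty subset of $\mathcal M_g(\mathbb C)$, open in the complex topology, whose members are not dominated by any cover of the line with $m(\pi)\le m$. In particular, given $e$, the generic curve of sufficiently large genus is not dominated by any Galois cover of the line whose group has exponent dividing $e$.*

**Proof.** Put $R=2\cdot10^4m$. Surface groups are residually finite, so there is a closed hyperbolic surface $Y_0$, of genus $g_0$ say, whose injectivity radius exceeds $2R$ everywhere. Cut it along a non-separating simple closed geodesic, of length $\ell$, to obtain $Y'$. For each $r$ with $1\le r\le g_0-1$, fix a hyperbolic surface $T_r$ of genus $r$ with two geodesic boundary components of length $\ell$.

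Write $g-1=n(g_0-1)+r$. Glue $n$ copies of $Y'$ in a chain, as in the infinite cyclic cover of $Y_0$, and join the two ends by $T_r$. The result has genus $g$. Its injectivity radius exceeds $2R$ outside $T_r$ and a bounded number of the copies of $Y'$. For large $g$, this therefore holds on more than three quarters of its area.

Nearby surfaces are $(1+\epsilon)$-bi-Lipschitz to this one. So each of them has injectivity radius greater than $R$ on more than half its area, and 1.4 gives the first claim.

A non-empty open set contains a point which is generic over $\overline{\mathbb Q}$. All such points are conjugate under ${\rm Aut}(\mathbb C)$, and domination by a Galois cover with a given group is preserved under conjugation. Taking $m=\beta(4,e)$ gives the second claim. ∎

A large injectivity radius cannot exclude all solvable covers. Let $C_0$ have genus 2, and let $C_{i+1}\to C_i$ be the unramified cover with group $H_1(C_i,\mathbb Z/2)$. These covers are characteristic, so each $C_i$ is Galois over the hyperelliptic line of $C_0$, with group a 2-group. Surface groups are residually free [4], and hence residually finite 2-groups. It follows that the injectivity radius of $C_i$ tends to infinity uniformly. So a proof of ZC in full must use some other property of the generic curve.

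## 5. Generalisation to higher-dimensional varieties

For a compact target with no short essential loops, the argument of §2 needs only a bounded primitive of the area form on the universal cover. This is Gromov's condition of Kähler hyperbolicity [8].

**5.1. Theorem.** *Let $M$ be a compact Kähler manifold. Suppose that its Kähler form $\omega$ lifts to $d\theta$ on the universal cover, with $|\theta|\le\kappa$ everywhere. Let $\sigma$ be the length of a shortest essential loop in $M$. If $\pi:X\to\mathbb P^1$ is a cover of the line and there is a non-constant holomorphic map $f:X\to M$, then*
$$
\sigma\le3072\,\kappa\,m(\pi).
$$

**Proof.** We follow §2, with $S$ the branch locus of $\pi$ and $A=\int_Xf^*\omega=\int\rho^2d\mu>0$. Lemma 2.1 is unchanged.

For each circuit $c$ choose a lift of $f\circ c$, and let $a(c)$ be the integral of $\theta$ over it. Then $|a(c)|\le\kappa|c|$. Property (ii) still holds, since the translates of $\theta$ by deck transformations are also primitives of $\omega$. As in 2.2, we get $|b(\Sigma)|\le2\kappa|\Sigma|$. If $|\Sigma|<\sigma$, then $f$ is trivial on $\pi_1(\Sigma)$, and so $b(\Sigma)=0$.

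Take $\lambda=\sigma/(24m(\pi))$. When $|\Sigma|\ge\sigma$, the edges with $|\gamma|\ge\lambda$ account for at least half of $|\Sigma|$. The summation in 2.3 now gives $A\le8\kappa\cdot16A/\lambda$, which is the assertion. ∎

Bounded symmetric domains have such primitives [8]. Let $\Gamma$ be a torsion-free cocompact lattice acting holomorphically on one of them. Let $\Gamma_i$ be a decreasing sequence of normal subgroups of finite index with trivial intersection. For the corresponding quotients, $\kappa$ is fixed while $\sigma\to\infty$. So, given $e$ and for large $i$, the quotient by $\Gamma_i$ has no non-constant point over any Galois extension of $\mathbb C(t)$ of exponent dividing $e$.

## 6. Other fields, and proof of Theorem 1.5

**6.1. Proposition.** *Let $k,K,L,e$ be as in 1.5. There exists $B=B(K,e)$ such that, for $N>B$, every point of $X_0(N)(L)$ is algebraic over $k$.*

**Proof.** Choose a transcendence basis $t_1,\ldots,t_r$ of $K/k$, and put $s=[K:k(t_1,\ldots,t_r)]$. Suppose $P\in X_0(N)(L)$ is not algebraic over $k$. Let $i$ be least such that $j(P)$ is algebraic over $k(t_1,\ldots,t_i)$. By the exchange property, $j(P)$ is transcendental over the algebraic closure $F$ of $k(t_l:l\ne i)$.

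The point $P$ is defined over a finite Galois subextension $L_0/K$ of $L/K$. The fields
$$
L_0F\supset KF\supset F(t_i)
$$
correspond to maps $X\to Z\to\mathbb P^1$ of curves over $F$. The first map is Galois, with group of exponent dividing $e$. The second has degree at most $s$. The point $P$ gives a non-constant map $X\to X_0(N)$. All of this descends to the algebraic closure of a finitely generated field, which embeds in $\mathbb C$. So we may work over $\mathbb C$.

Let $\pi:X\to\mathbb P^1$ be the composite, and let $H$ be a subgroup of its monodromy group generated by four elements. Take a point $x$ in an unramified fibre, with image $z\in Z$. The stabiliser of $z$ in $H$ has index at most $s$. By Schreier's lemma it is generated by $4s$ elements. It acts on the fibre of $X$ over $z$ through a finite group of exponent dividing $e$. Hence the $H$-orbit of $x$ has at most $s\beta(4s,e)$ elements.

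So $m(\pi)\le s\beta(4s,e)$, and 1.3 bounds $N$. ∎

**6.2. Proof of Theorem 1.5.** A cyclic subgroup of $E$ of order $N$, defined over $L$, gives a point of $X_0(N)(L)$ lying over $j(E)$. So (a) follows from 6.1.

For (b), fix $N>B$. By 6.1, all $L$-points of $X_0(N)$ are defined over a proper subfield of $L$. Fehm [7] showed that this cannot happen over a large field, and in our case a direct argument is short.

The function $x=1/j$ is a local parameter at the rational cusp $\infty$. Let $U\subset X_0(N)$ be the open set on which $x$ is regular, and consider the curve over $K$ given by
$$
V=\{(P,Q)\in U\times U:\ x(P)=t_1\,x(Q)\}.
$$
The $K$-rational point $(\infty,\infty)$ is a smooth point of $V$. If $(P,Q)\in V(L)$, then $x(P)$ and $x(Q)$ are algebraic over $k$, while $t_1$ is not. So both are zero. The smooth locus of $V$ therefore has a finite, non-empty set of $L$-points, and $L$ is not large. ∎

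Our argument does not apply to number fields. For elliptic curves defined over $\mathbb Q$, the torsion over the compositum of all cubic fields is determined in [6]. The analogue of 1.5(a) would allow the curve itself to be defined over the infinite extension.

**6.3. Question.** Let $L$ be a Galois extension of $\mathbb Q$ of finite exponent. Is $\#E(L)_{\rm tors}$ bounded as $E$ runs over all elliptic curves defined over $L$?
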